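\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\sr}{sr}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfH}{\mathbf H}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calV}{\mathcal V}
\newcommand{\scrF}{\mathscr F}
\newcommand{\frg}{\mathfrak g}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Arithmeticity and linearity of lattices on Euclidean buildings}
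\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove that a uniform lattice on an irreducible Euclidean building of dimension at least two is arithmetic if and only if the building is Bruhat--Tits, if and only if the lattice has a linear representation with infinite image. In particular, all uniform lattices on exotic buildings of types $\tilde C_2$ and $\tilde G_2$ are non-linear.

We also prove that Galois lattices, uniform or not, do not exist in higher rank. This answers a question of Bader, Caprace and L\'ecureux and extends the arithmeticity theorem of Margulis and Venkataramana to the full automorphism group of the building.
\end{abstract}

\section{Introduction}

Let $X$ be a thick, locally finite, irreducible Euclidean building of dimension at least two. The basic examples are the Bruhat--Tits buildings of simple algebraic groups $\bfG$ over non-archimedean local fields $k$, and all lattices in $\bfG(k)$ are arithmetic by the work of Margulis and Venkataramana \cite{Mar91,Ven88}. This leaves two ways in which a lattice on $X$ could fail to be arithmetic. First, the building may be \emph{exotic}, that is, not Bruhat--Tits. This is the case for the simple lattices of Titz Mite and Witzel \cite{TW25}. Second, if $k$ has positive characteristic then $\Aut(X)$ maps to the infinite group $\Aut(k)$, and the lattice might have infinite image. Bader, Caprace and L\'ecureux call such a group a \emph{Galois lattice} and leave open whether one exists \cite[Section~1.1]{BCL19}. We show that the second possibility does not occur, and that the first one is characterized by the absence of linear representations.

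\begin{introtheorem}[Main theorem]\label{thm:main}
Let $X$ be a thick, locally finite, irreducible Euclidean building of dimension at least two and let $\Gamma<\Aut(X)$ be a uniform lattice. The following are equivalent.
\begin{enumerate}
\item $X$ is a Bruhat--Tits building.
\item $\Gamma$ is arithmetic.
\item $\Gamma$ is linear over a field.
\item There is a commutative ring $R$ and a homomorphism $\Gamma\to\GL_n(R)$ with infinite image.
\end{enumerate}
\end{introtheorem}

The theorem combines two independent results. The first does not require the lattice to be uniform.

\begin{introtheorem}\label{thm:galois}
Let $\bfG$ be an absolutely simple adjoint group of rank at least two over a non-archimedean local field $k$ and let $X$ be its building. Every lattice in $\Aut(X)$ has finite image in $\Aut(k)$ and is arithmetic. In particular, every lattice on a thick, locally finite, irreducible Euclidean building of dimension at least three is arithmetic.
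\end{introtheorem}

\begin{introtheorem}\label{thm:linear}
Let $X$ be a thick, locally finite building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. If some uniform lattice on $X$ has a linear representation with infinite image over a commutative ring, then $X$ is Bruhat--Tits.
\end{introtheorem}

Together with the rigidity theorem of Kleiner and Leeb \cite{KL97}, Theorem~\ref{thm:galois} determines the groups that are quasi-isometric to a Bruhat--Tits building. This is new in positive characteristic.

\begin{introcorollary}\label{cor:qi}
Let $\bfG$, $k$ and $X$ be as in Theorem~\ref{thm:galois}. A finitely generated group is quasi-isometric to $X$ if and only if its quotient by some finite normal subgroup is a uniform arithmetic lattice on $X$. If $k$ has positive characteristic and $\bfG$ is not of absolute type $A$, there is no such group, and $X$ covers no finite complex.
\end{introcorollary}

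Theorem~\ref{thm:linear} restricts the finite quotients of every uniform exotic lattice. It applies for instance to Kantor's $\tilde G_2$-lattice associated with the Lyons group \cite{Kan81} and to the exotic $\tilde C_2$-lattices of \cite{Ess13,ST25}.

\begin{introcorollary}\label{cor:quotients}
Let $\Gamma$ be a uniform lattice on an exotic building. For every $n$ there is a single finite quotient of $\Gamma$ through which all homomorphisms $\Gamma\to\GL_n(R)$, for all commutative rings $R$, factor. Consequently, whether a lattice as in Theorem~\ref{thm:main} is arithmetic depends only on its profinite completion.
\end{introcorollary}

The closest earlier work is \cite{BCL19}. It proves Theorem~\ref{thm:linear} in type $\tilde A_2$, shows that Galois lattices of higher rank would be non-linear, and constructs Galois lattices in rank one. The proof in type $\tilde A_2$ depends on a theorem of Schleiermacher about projectivity groups of projective planes, whose analogue for quadrangles and hexagons is not known. For this reason L\'ecureux and Witzel obtain non-linearity in the other types only under a hypothesis on the projectivity group \cite[Theorem~F]{LW26}.

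It is conjectured that every non-arithmetic uniform lattice on $X$ is virtually simple \cite[Conjecture~1.5]{BCL19}, \cite[Conjecture~B]{LW26}. A uniform Galois lattice would have been a counterexample because $\Aut(k)$ is profinite. Theorem~\ref{thm:galois} settles the conjecture for Bruhat--Tits buildings, hence in all dimensions above two. We do not prove it for exotic buildings, where Corollary~\ref{cor:quotients} bounds the finite quotients only in each linear degree separately.

\medskip

Theorem~\ref{thm:galois} rests on two elementary facts about semilinear maps of vector spaces over $k$. One of them implies that, if a lattice embeds into $\Aut(k)$, then the apartment of a regular element stays out of the cusps and is therefore periodic. The other shows that an element of the lattice translating a periodic apartment along a wall induces a field automorphism of finite order. So no lattice embeds into $\Aut(k)$, and the normal subgroup property finishes the proof.

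For Theorem~\ref{thm:linear} we use Lyapunov exponents, as in Margulis's first proof of superrigidity, to map almost every apartment of the polygon $\partial X$ isometrically into the spherical building of an algebraic group. As in \cite{BCL19}, projectivities are essential, but we only need them to show that this map is continuous. It is then an isometric embedding of the whole polygon, and the root groups of $\partial X$ are found among the unipotent elements of the target. No analogue of Schleiermacher's theorem is needed.

Section~\ref{sec:buildings} recalls the facts on buildings that we use. Theorem~\ref{thm:galois} is proved in Section~\ref{sec:galois}. Section~\ref{sec:measures} sets up the measure on the space of apartments, and Section~\ref{sec:linear} contains the proof of Theorem~\ref{thm:linear}. The Main Theorem and the corollaries are deduced in Section~\ref{sec:consequences}.

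\section{Buildings and lattices}\label{sec:buildings}

Throughout, $X$ is a thick, locally finite, irreducible Euclidean building of dimension at least two, with its $\CAT(0)$ metric and its complete system of apartments. Its spherical building at infinity is $\partial X$. General references are \cite{AB08,Wei09}.

A \emph{lattice} on $X$ is a subgroup $\Gamma<\Aut(X)$ with finite chamber stabilizers such that $\sum 1/|\Gamma_C|<\infty$, where $C$ runs over representatives of the orbits of chambers. It is \emph{uniform} if there are finitely many orbits. Theorems~\ref{thm:galois} and~\ref{thm:linear} are insensitive to passing to finite index subgroups, so in their proofs all lattices are taken to preserve types.

\subsection{Bruhat--Tits buildings}

We call $X$ \emph{Bruhat--Tits} if it is the building of an absolutely simple adjoint group $\bfG$ over a non-archimedean local field $k$. In that case lattices on $X$ are the same as lattices in the locally compact group $\Aut(X)$. A lattice is \emph{arithmetic} if $X$ is Bruhat--Tits and a finite index subgroup is an arithmetic lattice in $\bfG(k)$.

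\begin{theorem}[{\cite{Tit86}, \cite[Chapters~27 and~28]{Wei09}}]\label{thm:classification}
The building $X$ is Bruhat--Tits if and only if $\partial X$ is Moufang. This is always the case if $\dim X\ge3$.
\end{theorem}

Suppose that $X$ is the building of $\bfG$ over $k$ and let $A$ be its group of type-preserving automorphisms. The subgroup $G^+<\bfG(k)$ generated by the root groups is simple, acts strongly transitively on $X$ and has property (T), see \cite[Chapters~I and~III]{Mar91}. It is closed, normal and cocompact in $A$. Hence $A$ and its lattices have property (T). An automorphism centralizing $G^+$ has bounded displacement and is therefore trivial.

Every $g\in\Aut(X)$ is induced by a unique automorphism of $\bfG$ that is semilinear over a field automorphism $\sigma_g\in\Aut(k)$, and the kernel of the homomorphism $\sigma$ contains $\bfG(k)$ with finite index \cite{Tit74,BT73}, see also \cite[Section~1.1]{BCL19}. In particular, $g$ acts $\sigma_g$-semilinearly on the Lie algebra $\frg$ of $\bfG$. Recall that all automorphisms of $k$ preserve the absolute value.

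Let $F\subseteq X$ be an apartment and let $\mathbf S$ be the corresponding maximal split torus. We regard its roots as linear forms on the translations of $F$, in such a way that $\log|\alpha(s)|=\alpha(\tau)$ if $s\in\mathbf S(k)$ translates $F$ by $\tau$. We include $\alpha=0$ in the next lemma and fix any norm on $\frg$.

\begin{lemma}\label{lem:translation}
Let $g\in A$ preserve $F$ and act on it as the translation $\tau$. Then $g$ preserves each weight space $\frg_\alpha$, and the ratio of $\|g^nw\|$ to $e^{n\alpha(\tau)}\|w\|$ is bounded away from $0$ and $\infty$ for $n\in\ZZ$ and $0\ne w\in\frg_\alpha$.
\end{lemma}

\begin{proof}
The element $g$ preserves $\mathbf S$ and acts on the roots through its linear part, which is trivial. So it preserves $\frg_\alpha$. Choose $m\ge1$ and $s\in\mathbf S(k)$ such that $s$ translates by $m\tau$. All the elements $s^{-j}g^{mj}$ fix a vertex $x\in F$. They therefore preserve the Lie algebra of the Bruhat--Tits group scheme at $x$, which is a lattice in $\frg$ over the valuation ring, and are isometries of the associated norm. Finally, $s$ acts on $\frg_\alpha$ as the scalar $\alpha(s)$.
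\end{proof}

\subsection{The polygon at infinity}\label{sec:polygon}

Now let $\dim X=2$. Then $\partial X$ is a thick generalized $m$-gon with $m\in\{3,4,6\}$, whose edges have length $\pi/m$. We write $\Delta$ for its set of edges, $\Delta_1$ and $\Delta_2$ for its sets of vertices of the two types, and $R_u$ for the set of neighbors of a vertex $u$. These sets are compact and metrizable in the cone topology, adjacency is closed and opposition is open \cite{GKVW12}.

If $u$ and $z$ are opposite vertices and $a\in R_u$, there is a unique geodesic from $u$ through $a$ to $z$. By compactness and uniqueness it depends continuously on $(u,a,z)$. Its penultimate vertex is denoted $[u\to z](a)$. The bijection $[u\to z]\colon R_u\to R_z$ is called a \emph{perspectivity}, and its inverse is $[z\to u]$. An \emph{even projectivity} of $R_u$ is a composition of an even number of perspectivities that starts and ends at $u$. We use two standard facts.

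\begin{enumerate}
\item The set $R_u$ is the space of ends of a thick, locally finite tree $T_u$, the \emph{panel tree}. If $z$ is opposite $u$, the union of the geodesic lines from $z$ to $u$ in $X$ is isometric to $T_u\times\RR$ and to $T_z\times\RR$. The resulting isometry $T_u\to T_z$ induces $[u\to z]$, see \cite[Chapters~10 and~11]{Wei09}.
\item The even projectivities act $2$-transitively on $R_u$, see \cite{Kna88} or \cite[Lemma~1.5.1]{VM98}.
\end{enumerate}

The law of the endpoint of a non-backtracking random walk on $T_u$ has no atoms and full support. Its class does not depend on the starting vertex and is called the \emph{visual class} on $R_u$. It is preserved by perspectivities.

The polygon $\partial X$ is \emph{Moufang} if for every geodesic $u_0,\dots,u_m$ the automorphisms fixing all neighbors of $u_1,\dots,u_{m-1}$ act transitively on $R_{u_0}\smallsetminus\{u_1\}$.

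\section{Galois lattices}\label{sec:galois}

In this section $X$ is the building of $\bfG$ over $k$ and $\Gamma<A$ is a lattice. In characteristic zero $\Aut(k)$ is finite, so we assume that $k=\FF_q((t))$ has characteristic $p$. We write $\calO=\FF_q[[t]]$ and normalize $|t|=q^{-1}$.

\subsection{Semilinear maps}

The first lemma uses a version of Dedekind's independence of automorphisms for convergent series.

\begin{lemma}\label{lem:commuting}
Let $a$ and $b$ be commuting semilinear bijections of a one-dimensional vector space over $k$, with field automorphisms $\sigma_a$ and $\sigma_b$. If $a$ multiplies norms by some $\delta<1$ and $b$ preserves norms, then $\sigma_b$ has finite order.
\end{lemma}

\begin{proof}
Identify the space with $k$. Letting $T$ act as $a$ makes $\calO$ a module over $\FF_p[[T]]$. It is finitely generated because $\calO$ is complete and $\calO/a(\calO)$ is finite. The map $b$ is an endomorphism of this module, so the Cayley--Hamilton theorem gives a relation
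\[
\sum_{i\ge0}\sum_{j=0}^d c_{ij}\,a^ib^j=0\quad\text{on }\calO,
\]
with $c_{ij}\in\FF_p$ not all zero. We have $a^ib^j(x)=\lambda_{ij}\,\sigma_a^i\sigma_b^j(x)$ with $|\lambda_{ij}|=\delta^i$. Fix $x\in\calO$ and evaluate the relation at $1,x,x^2,\dots$. This shows that
\begin{equation}\label{eq:dedekind}
\sum_{i\ge0}\sum_{j=0}^d c_{ij}\lambda_{ij}\,f\big(\sigma_a^i\sigma_b^j(x)\big)=0
\end{equation}
for every monomial $f$, hence for every polynomial $f$ over $k$. Polynomials are uniformly dense in the continuous functions $\calO\to k$ \cite{Kap50}, so \eqref{eq:dedekind} holds for all of these.

Suppose that $\sigma_b$ has infinite order. Choose $x$ not fixed by $\sigma_b^{d!}$, so that $x,\sigma_b(x),\dots,\sigma_b^d(x)$ are distinct. Choose $(i_0,j_0)$ with $c_{i_0j_0}\ne0$ and $i_0$ minimal. Let $f$ be the indicator function of a ball that contains $\sigma_a^{i_0}\sigma_b^j(x)$ for $j=j_0$ and for no other $j\in\{0,\dots,d\}$. Then one term of \eqref{eq:dedekind} has absolute value $\delta^{i_0}$ and all others have absolute value at most $\delta^{i_0+1}$. This is a contradiction.
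\end{proof}

The \emph{spectral radius} of a semilinear bijection $g$ of a finite-dimensional vector space over $k$ is $\sr(g)=\lim\|g^j\|^{1/j}$. It does not depend on the norm.

\begin{lemma}\label{lem:radius}
Let $g$ be a semilinear bijection of an $n$-dimensional vector space $V$ over $k$, and let $E$ be a finite group of semilinear bijections of $V$ that maps injectively to $\Aut(k)$. Put $E'=\bigcap_{i=0}^n g^iEg^{-i}$. If $\sr(g)>1$, then
\[
|E'|\le n!\cdot[\FF_q:\FF_p]\cdot\log_q\sr(g).
\]
\end{lemma}

\begin{proof}
By Galois descent, $V$ is spanned by vectors fixed by $E$. So there is such a vector $w$ for which the span $V'$ of the vectors $w_i=g^iw$, $i\ge0$, satisfies $\sr(g|_{V'})=\sr(g)$. Let $d=\dim V'$. Then $w_0,\dots,w_{d-1}$ is a basis and $w_d=\sum_{i<d}c_iw_i\neq0$. The group $E'$ fixes $w_0,\dots,w_d$, so all $c_i$ lie in its fixed field $k'$. Thus $|c_i|\in q^{e\ZZ}\cup\{0\}$, where $e\ge|E'|/[\FF_q:\FF_p]$ is the ramification index of $k/k'$. We claim that
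\[
\sr(g)=r,\qquad\text{where } r=\max_i|c_i|^{1/(d-i)}.
\]
Then $\log_q\sr(g)$ is a positive multiple of $e/n!$ and the lemma follows.

The claim is a standard property of Newton polygons, cf.\ \cite[Chapter~14]{Ked10}, and can be checked as follows. For the norm $\|\sum x_iw_i\|=\max|x_i|r^i$ on $V'$ we have $\|g\|\le r$. Let $i_0$ be minimal with $|c_{i_0}|=r^{d-i_0}$. Consider a vector $v=\sum x_iw_i\ne0$ whose norm is attained only at indices $i\ge i_0$, for instance $w_{d-1}$. The coordinates of $gv$ are $y_i=\sigma_g(x_{i-1})+\sigma_g(x_{d-1})c_i$, where $x_{-1}=0$. For $i<i_0$ we get $|y_i|r^i<r\|v\|$. If the norm of $v$ is attained at $d-1$, then $|y_{i_0}|r^{i_0}=r\|v\|$. Otherwise it is attained at some $i<d-1$, and $|y_{i+1}|r^{i+1}=r\|v\|$. So $gv$ is a vector of the same kind with $\|gv\|=r\|v\|$. Iterating proves the claim.
\end{proof}

\subsection{Periodic apartments}

We need the usual closing argument, cf.\ \cite{CC15} for the cocompact case.

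\begin{lemma}\label{lem:regular}
There are an element $\gamma\in\Gamma$ and an apartment $F$ such that $\gamma$ acts on $F$ as a non-trivial translation and the centralizer of $\gamma$ preserves $F$.
\end{lemma}

\begin{proof}
Let $s\in G^+$ translate an apartment in a regular direction, let $x$ be a point of that apartment, and let $U<A$ be the open subgroup fixing the unit ball around $x$ pointwise. By Poincar\'e recurrence on $\Gamma\backslash A$ there is an element $\gamma=us^nu'\in\Gamma$ with $u,u'\in U$ and $n\ge1$. Near $x$ the segments $[x,\gamma^{\pm1}x]$ coincide with $[x,s^{\pm n}x]$. So the union of the segments $\gamma^j[x,\gamma x]$ is a local geodesic, hence an axis of $\gamma$, and its direction is regular. The union of the lines parallel to it is an apartment $F$. Since all axes of $\gamma$ are parallel, the centralizer of $\gamma$ preserves $F$. Since $\gamma$ preserves types and fixes a regular point of $\partial F$, it acts on $F$ as a translation.
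\end{proof}

\begin{proposition}\label{prop:kernel}
The homomorphism $\sigma\colon\Gamma\to\Aut(k)$ is not injective.
\end{proposition}

\begin{proof}
Suppose that it is. Let $\gamma$ and $F$ be as in Lemma~\ref{lem:regular} and put $n=\dim\frg$. By Lemma~\ref{lem:translation} the spectral radius of $\gamma$ on $\frg$ exceeds $1$. For a chamber $C$ of $F$ apply Lemma~\ref{lem:radius} to $g=\gamma$ and $E=\Gamma_C$. Then $E'$ is the subgroup fixing $C,\gamma C,\dots,\gamma^nC$, and its order is bounded independently of $C$. So is its index in $\Gamma_C$, because $\gamma$ moves all chambers of $F$ by the same distance. Thus $|\Gamma_C|$ is bounded on $F$. As $\Gamma$ is a lattice, the chambers of $F$ lie in finitely many $\Gamma$-orbits.

Write each chamber $C$ of $F$ as $h_CC_{i}$, where $h_C\in\Gamma$ and $C_i$ is one of finitely many representatives. The element $h_C^{-1}\gamma h_C$ moves $C_i$ by a bounded distance, so there are only finitely many possibilities for the pair $(i,h_C^{-1}\gamma h_C)$. If $C$ and $C'$ give the same pair, then $h_{C'}h_C^{-1}$ commutes with $\gamma$ and takes $C$ to $C'$. Hence the centralizer $Z$ of $\gamma$ in $\Gamma$ acts on $F$ through a finite index subgroup of the affine Weyl group. The kernel of this action is finite.

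Fix a root $\alpha$. Since $\dim F\ge2$, there are $a,b\in Z$ acting as translations $\tau_a$ and $\tau_b\ne0$ with $\alpha(\tau_a)<0=\alpha(\tau_b)$. All conjugates $b^jab^{-j}$ act on $F$ in the same way, so there are finitely many of them. After replacing $b$ by a power, $a$ and $b$ commute. By Lemma~\ref{lem:translation}, their actions on the top exterior power of $\frg_\alpha$ satisfy the hypotheses of Lemma~\ref{lem:commuting}. So $\sigma_b$ has finite order while $b$ has infinite order, a contradiction.
\end{proof}

\subsection{The normal subgroup property}

Margulis's normal subgroup theorem is stated for lattices in $\bfG(k)$. His argument \cite[Chapter~IV]{Mar91} also applies to lattices in $A$, and we give the details.

\begin{proposition}\label{prop:nst}
Every non-trivial normal subgroup $N$ of $\Gamma$ has finite index.
\end{proposition}

\begin{proof}
Let $c$ be a chamber at infinity of the apartment of $\mathbf S$ and let $B<A$ be its stabilizer. Then $B$ is amenable, since $B\cap G^+$ is amenable and $B/(B\cap G^+)\cong A/G^+$ is compact. So whenever $\Gamma/N$ acts on a compact metrizable space $M$, there is a measurable $\Gamma$-map from $A/B$ to the probability measures on $M$ \cite[Section~4.3]{Zim84}. We will show that $N$ is ergodic on $A/B$. Then this map is essentially constant, so $\Gamma/N$ is amenable. Having property (T), it is finite.

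Let $f$ be the indicator function of an $N$-invariant Borel subset of $A/B$ and fix a simple root $\alpha$. The unipotent radical opposite $c$ decomposes as $V\rtimes L$, where $L$ is the root group of $-\alpha$ and $V\ne1$. The map $(v,l)\mapsto vlc$ identifies $V\times L$, with the class of its Haar measure, with a conull subset of $A/B$. Choose $s\in\mathbf S(k)\cap G^+$ that centralizes $L$ and contracts $V$. After passing to a power of $s$, there is a compact open subgroup $V_0<V$ such that the groups $V_n=s^nV_0s^{-n}$ are decreasing. For $g\in A$ define a function on $A/B$ by $f_g(vlc)=f(glc)$. Almost every $g$ has the following two properties.

\emph{(a) The functions $f(gs^n\,\cdot\,)$ converge in measure to $f_g$.} Indeed, $f(gs^nvlc)=f(g\,s^nvs^{-n}\,lc)$. For fixed $g_0$, regard $v\mapsto f(g_0v\,\cdot\,c)$ as a map from $V$ to $L^1(L)$, using a probability measure in the Haar class of $L$. By martingale convergence almost every $v_0\in V$ is a Lebesgue point of this map with respect to the cosets $v_0V_n$. This gives (a) for $g=g_0v_0$, and so for almost every $g$ by Fubini's theorem.

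\emph{(b) Every point of $\Gamma gG^+$ is an accumulation point of $(\Gamma gs^n)_{n\ge0}$ in $\Gamma\backslash A$.} Indeed, for an open set $O\subseteq\Gamma\backslash A$, the set of points whose forward orbit visits $O$ infinitely often is $s$-invariant and contains almost all of $O$. By the Mautner phenomenon it is essentially invariant under $V$ and under the opposite unipotent group, which together generate $G^+$. So it contains almost all of $OG^+$. Now let $O$ run through a countable basis.

Let $g$ satisfy (a) and (b), let $1\ne\eta\in N$ and let $h\in G^+$. There are $\gamma_j\in\Gamma$ and $n_j\to\infty$ with $g_j=\gamma_jgs^{n_j}\to gh$. As $N$ is normal in $\Gamma$, the function $f(gs^{n_j}\,\cdot\,)$ is invariant under $g_j^{-1}\eta g_j$. In the limit, $f_g$ is essentially invariant under $(gh)^{-1}\eta(gh)$. The group generated by these elements, for $h\in G^+$, is normalized by $G^+$. It meets $G^+$ non-trivially because $g^{-1}\eta g$ does not centralize $G^+$. By simplicity it contains $G^+$, so $f_g$ is essentially constant.

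This means that the function $g\mapsto f(gc)$ on $A$ is essentially right invariant under the root group of $-\alpha$, for every simple root $\alpha$. These groups and $B$ generate $A$, so $f$ is essentially constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
By Propositions~\ref{prop:kernel} and~\ref{prop:nst} the image $\sigma(\Gamma)$ is finite. So $\Gamma\cap\bfG(k)$ has finite index in $\Gamma$ and is a lattice in $\bfG(k)$. Since $\bfG$ has rank at least two, it is arithmetic by \cite[Chapter~IX]{Mar91} and \cite{Ven88}. The last assertion follows from Theorem~\ref{thm:classification}.
\end{proof}

\section{Random apartments}\label{sec:measures}

In this section and the next, $X$ has dimension two and $\Gamma$ is a uniform lattice on $X$. The measures that we need appear in \cite{Par06,BCL19,BFL23,LW26}. We derive their properties in the form in which we use them.

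Let $\Sigma$ be the Coxeter complex of $X$, with a special vertex $o$ as origin. The affine Weyl group is $W=\Lambda\rtimes W_0$, where $\Lambda$ is the group of translations. Let $\scrF$ be the space of type-preserving isometric embeddings $F\colon\Sigma\to X$. It carries commuting actions of $\Gamma$ and $W$. Fix a sector with tip $o$. We write $c_+(F)\in\Delta$ for the edge at infinity of its image under $F$, and $c_-(F)$ for that of the opposite sector.

For a wall $L$ of $\Sigma$ let $q_L+1$ be the number of chambers of $X$ containing the image of a panel of $L$. It depends neither on the panel nor on the embedding. Call a finite convex union of chambers of $\Sigma$ a \emph{patch}. Suppose that a chamber $C$ is adjacent to a patch $D$ across the wall $L$. Then $L$ is the only wall that cuts the combinatorial convex hull $D'$ of $D\cup C$ but not $D$. Every embedding of $D$ has exactly $q_L$ extensions to $D'$, one for each possible image of $C$, by \cite[Theorem~5.73]{AB08}. Any inclusion of patches factors into such steps. Therefore
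\[
\mu\{F : F|_D=F_0|_D\}=\prod_{L\text{ cuts }D}q_L^{-1}
\]
defines a Radon measure $\mu$ on $\scrF$. It is invariant under $\Gamma\times W$ and, after scaling, induces a $W$-invariant probability measure on the compact space $\Gamma\backslash\scrF$.

For a vertex $x$ of the type of $o$, let $\nu_x$ be the law of $c_+(F)$ given $F(o)=x$. These are the harmonic measures on $\Delta$. They have full support and are mutually absolutely continuous \cite[Section~3]{Par06}. We equip $\Delta$ with their class $\nu$, and $\Delta_1,\Delta_2$ with its images.

\begin{lemma}\label{lem:measures}
\begin{enumerate}
\item Let $u$ be the vertex of $c_+(F)$ of a given type and $z$ the opposite vertex of $c_-(F)$. The conditional law of the other vertex of $c_+(F)$, given $u$ or given $(u,z)$, lies in the visual class on $R_u$.
\item Every edge is opposite almost every edge. Every vertex is opposite almost every vertex of the opposite type.
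\item The image of $\mu$ under $(c_+,c_-)$ has the same null sets as $\nu\otimes\nu$.
\item The actions of $\Lambda$ on $\Gamma\backslash\scrF$ and of $\Gamma$ on $\Delta\times\Delta$ are ergodic.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $L$ be the wall through $o$ whose ends are mapped to $u$ and $z$, and let $C$ be a chamber adjacent to $L$ on the side of the fixed sector. Let $J\subseteq L$ be a segment containing the panel $C\cap L$. An embedding of $J$ has $q_L+1$ extensions to the convex hull of $J\cup C$, one for each possible image of $C$, and they all have the same mass. Letting $J$ grow shows that $F(C)$ is uniformly distributed given $F|_L$. Likewise, given $F$ on the strip between $L$ and a parallel wall $L'$, a chamber just beyond $L'$ takes each of its $q_{L'}$ possible positions with equal probability. So given $F|_L$, the image of the half-plane follows a non-backtracking random walk in $T_u$. The claim follows because $F|_L$ determines $(u,z)$.

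2. An edge that is not opposite $c$ is the projection of $c$ to one of its two vertices. The edges that are projections of $c$ to their vertex of a given type form a null set by 1, since there is one at each such vertex and the visual class has no atoms. The statement about vertices follows.

3. Let $D$ be a patch in the fixed sector that contains $o$. Two embeddings of $D$ and $-D$ that take $o$ to $x$ extend to the convex hull of $D\cup-D$ if and only if their germs at $x$ are opposite, and the extension is then unique. All embeddings of a patch have the same mass. So the law of $(c_+,c_-)$ given $F(o)=x$ is proportional to the restriction of $\nu_x\otimes\nu_x$ to the opposite pairs whose apartment contains $x$. Now vary $x$ and use 2.

4. This is Hopf's argument. Let $t_1,t_2$ be a basis of $\Lambda$ in the interior of the fixed sector, and let $h$ be a $\Gamma$-invariant function on $\scrF$ that depends only on the restriction to a patch. By the mean ergodic theorem both averages $n^{-2}\sum_{1\le i,j\le n}h(F\circ\pm(it_1+jt_2))$ converge in $L^2$ to the projection $\bar h$ of $h$ to the $\Lambda$-invariant functions. Along a subsequence they converge almost everywhere. Two embeddings with the same $c_+$ agree on a subsector, up to a translation. So $\bar h$ is essentially a function of $c_+$, and likewise a function of $c_-$. By 3 it is constant. Since such functions $h$ are dense, $\Lambda$ is ergodic. The second assertion now follows from 3.
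\end{proof}

By the $W$-invariance of $\mu$, every edge of the apartment at infinity $\partial F$ has its law in the class $\nu$.

\section{Linear representations}\label{sec:linear}

We now assume that $\Gamma$ has a linear representation with infinite image and prove that $\partial X$ is Moufang. The group $\Gamma$ has property (T) by \cite{Opp24}. We start with the same reduction as \cite{BCL19}.

\begin{lemma}\label{lem:reduction}
There are a local field $K$, a connected absolutely simple adjoint $K$-group $\bfH$, and a homomorphism from a finite index subgroup of $\Gamma$ to $\bfH(K)$ with unbounded and Zariski dense image.
\end{lemma}

\begin{proof}
We may assume that the ring $R$ is finitely generated. The map from $\GL_n(R)$ to the product of the groups $\GL_n(R/\mathfrak p)$, over the finitely many minimal primes $\mathfrak p$, has nilpotent kernel. An infinite quotient of $\Gamma$ is not amenable, so one of the images of $\Gamma$ in these factors is not virtually solvable. Taking a simple quotient of the identity component of its Zariski closure, we map a finite index subgroup Zariski densely to an absolutely simple adjoint group over a finitely generated field. The matrix entries of the image form an infinite subset of a finitely generated domain, which we choose so that the group is defined over it. Such a subset is unbounded under some embedding of the domain into a local field \cite[Lemma~2.1]{BG07}.
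\end{proof}

We replace $\Gamma$ by this subgroup and let it act through $H=\bfH(K)$ on the associated symmetric space or Bruhat--Tits building $Y$. The boundary $\partial Y$ with the angular metric $\angle$ is the spherical building of $\bfH$ and is $\CAT(1)$. Topological terms refer to the cone topology, for which $\angle$ is lower semicontinuous. We use the following standard facts \cite{Bor91,BH99,KL97}.

\begin{enumerate}
\item The \emph{type} $\theta(y)$ of $y\in\partial Y$ is its image in the model chamber. We have $\angle(y,y')\ge\angle(\theta(y),\theta(y'))$, with equality if and only if $y$ and $y'$ lie in a common closed chamber.
\item The points of a given type form a compact $H$-orbit. It is the set of $K$-points of a flag variety, and embeds equivariantly into a projective space over $K$. Call two points \emph{transverse} if they lie in opposite closed chambers. The points of the orbit that are transverse to a given point of $\partial Y$ include a non-empty Zariski open subset.
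\item Let $U_y$ be the group of $K$-points of the unipotent radical of the parabolic subgroup fixing $y$. It fixes every chamber containing $y$ and acts simply transitively on the points antipodal to $y$. With respect to any apartment containing $y$, it is generated by the root groups of the roots $\beta$ with $\beta(y)>0$.
\end{enumerate}

\subsection{The boundary map}

Finite groups have fixed points in $Y$ and $\Gamma$ is cocompact on $X$. So there is a $\Gamma$-equivariant, coarsely Lipschitz Borel map $f\colon X\to Y$. We study it using the following form of the multiplicative ergodic theorem. The non-ergodic case reduces to the ergodic one by ergodic decomposition.

\begin{theorem}[Karlsson--Margulis \cite{KM99}]\label{thm:km}
Let $T$ be a measure-preserving transformation of a standard probability space $\Omega$ and let $g\colon\Omega\to\operatorname{Isom}(Y)$ be measurable with finitely many values. Put $y_n=g(\omega)g(T\omega)\cdots g(T^{n-1}\omega)y_0$. For almost every $\omega$ the limit $\lambda=\lim d(y_0,y_n)/n$ exists, and if $\lambda>0$ there is a geodesic ray $r$ with $d(y_n,r(\lambda n))=o(n)$.
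\end{theorem}

We apply this to a translation $t\in\Lambda$ acting on $\Omega=\Gamma\backslash\scrF$. Choose a Borel section $\omega\mapsto F_\omega$ with $F_\omega(o)$ in a finite set, and $g(\omega)\in\Gamma$ with $F_\omega\circ t=g(\omega)F_{\omega t}$. Then $y_n$ is at bounded distance from $f(F_\omega(nt))$. So
\[
\lambda(t)=\lim_{n\to\infty}\tfrac1n\,d\big(fF(o),fF(nt)\big)
\]
exists for almost every $F$. It is a $\Lambda$-invariant function of $F$ and hence constant. Clearly $\lambda(2t)=2\lambda(t)$, and $\lambda$ is $W_0$-invariant because $\mu$ is. The next lemma is the classical deduction of positive drift from a spectral gap.

\begin{lemma}\label{lem:drift}
If $t\ne0$ then $\lambda(t)>0$.
\end{lemma}

\begin{proof}
Let $C\ni o$ be the fundamental chamber of $\Sigma$. Consider the Hilbert space of $\Gamma$-equivariant maps $h$ from the chambers of $X$ to $L^2(H)$, with $\|h\|^2=\int_\Omega\|h(F(C))\|^2$. For $w\in W$ let $M_w$ be the operator that averages over the chambers at Weyl distance $w$. Then
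\[
\langle M_wh,h\rangle=\int_\Omega\big\langle h(F(wC)),h(F(C))\big\rangle,
\]
and $M_w=M_{s_1}\cdots M_{s_l}$ for a reduced expression $w=s_1\cdots s_l$. The length of $nt$ is $n$ times that of $t$, so $M_{nt}=M_t^n$.

We claim that $\|M_t\|<1$. For a simple reflection $s$ whose panels have thickness $q_s+1\ge3$, the operator $M_s$ is self-adjoint with spectrum in $\{1,-1/q_s\}$. Hence
\[
\|M_sh\|^2\le\|h\|^2-\tfrac13\|h-M_sh\|^2 .
\]
A reduced expression for $t$ involves every simple reflection, because proper standard subgroups of $W$ are finite. So if $\|M_th_j\|\to1$ for unit vectors $h_j$, applying the inequality letter by letter gives $\|h_j-M_sh_j\|\to0$ for all $s$. Then the differences of the values of $h_j$ on adjacent chambers tend to $0$, and the values on a fixed chamber are almost $\Gamma$-invariant vectors with norms tending to $1$. By property (T) there is a non-zero invariant vector in $L^2(H)$. This is impossible since $\Gamma$ has unbounded image, and the claim follows.

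Suppose that $\lambda(t)=0$ and let $\varepsilon>0$. For a chamber $C'$ whose vertex of the type of $o$ is $x$, let $h_n(C')$ be the indicator function of $\{g\in H: d(gy_0,f(x))\le\varepsilon n\}$. For large $n$ we have $\|h_n\|^2\le e^{c\varepsilon n}$, where $c$ depends only on $Y$. Moreover $d(fF(o),fF(nt))\le\varepsilon n/2$ with probability tending to $1$, so $\langle M_t^nh_n,h_n\rangle\ge1$ for large $n$. Thus $1\le\|M_t\|\,e^{c\varepsilon}$, which is false for small $\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:boundary}
There is a $\Gamma$-equivariant Borel map $\phi$ from a conull subset of $\Delta_1\sqcup\Delta_2$ to $\partial Y$ such that, for almost every $F$, the map $\phi$ is defined on the vertices of $\partial F$ and preserves their distances.
\end{proposition}

\begin{proof}
For almost every $F$ and all $t\ne0$, Theorem~\ref{thm:km} provides a ray that tracks $fF(nt)$ sublinearly at speed $\lambda(t)$. Let $\xi_t\in\partial Y$ be its endpoint. Put $j(t)=\lambda(t)\xi_t$ and $j(0)=0$ in the Euclidean cone over $\partial Y$, which is $\CAT(0)$. The distance in this cone is the rate at which the corresponding rays diverge \cite[Section~II.4]{Bal95}, so
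\[
d(j(t),j(t'))=\lim_{n\to\infty}\tfrac1n\,d\big(fF(nt),fF(nt')\big).
\]
By translation invariance the sequence on the right converges to $\lambda(t'-t)$ in probability. Hence $d(j(t),j(t'))=\lambda(t'-t)$ almost surely.

In particular, $j(t+t')$ is the midpoint of $j(2t)$ and $j(2t')$. The $\CAT(0)$ inequality for its distance from $j(0)$ reads
\[
\lambda(t+t')^2+\lambda(t-t')^2\le2\lambda(t)^2+2\lambda(t')^2 .
\]
Substituting $(t+t',t-t')$ for $(t,t')$ gives the reverse inequality. So $\lambda^2$ is a quadratic form on $\Lambda$. Being $W_0$-invariant and non-zero, it is a multiple of the Euclidean form. We rescale $Y$ so that $\lambda(t)=|t|$. Then $\angle(\xi_t,\xi_{t'})$ is the angle between $t$ and $t'$.

For a vertex $u$ of $\partial X$ put $\phi(u)=y$ if $d(f(r(s)),r'(s))=o(s)$ for geodesic rays $r$ to $u$ and $r'$ to $y$. The condition does not depend on the rays and holds for at most one $y$. Every vertex of $\partial\Sigma$ is the direction of some $t\in\Lambda$, so $\phi$ has the required properties.
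\end{proof}

The following zero-one law goes back to Furstenberg. We will use it twice.

\begin{lemma}\label{lem:zeroone}
Let a group $\Pi$ act on a probability space $R$, preserving the measure class, and ergodically on $R\times R$. Let $\psi\colon R\to\PP(K^N)$ be measurable. Suppose that for every $g\in\Pi$ there is an $\ell_g\in\PGL_N(K)$ with $\psi\circ g=\ell_g\circ\psi$ almost everywhere. Then the preimage of every Zariski closed set is null or conull.
\end{lemma}

\begin{proof}
Push the measure forward by $\psi$. Among the irreducible Zariski closed sets of positive measure consider those of least dimension. Any two of them meet in a null set, so there are countably many, and they are permuted by each $\ell_g$. The pairs in $R\times R$ whose images lie in a common one form an invariant set of positive measure, hence a conull set. So one of them, say $Z_0$, has full measure. A closed set that does not contain $Z_0$ meets it in a set of smaller dimension, which is null.
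\end{proof}

By ergodicity $\phi$ has an essentially constant type $\theta_i$ on $\Delta_i$. Let $\calV_i\subseteq\partial Y$ be the set of points of type $\theta_i$. We discard from the domain of $\phi$ the vertices of $\Delta_i$ that are not mapped to $\calV_i$.

\begin{lemma}\label{lem:generic}
\begin{enumerate}
\item For every $y\in\partial Y$ and almost every vertex $z$, the point $\phi(z)$ is transverse to $y$.
\item For almost every edge, the images of its vertices lie in a common closed chamber.
\end{enumerate}
\end{lemma}

\begin{proof}
The smallest Zariski closed subset of $\calV_i$ of full measure is $\Gamma$-invariant, so it is all of $\calV_i$ by Zariski density. Now 1 follows from Lemma~\ref{lem:zeroone} and Lemma~\ref{lem:measures}.4.

Write $c_+(F)=\{u_1,u_2\}$ with $u_i\in\Delta_i$, and let $z$ be the vertex of $c_-(F)$ opposite $u_1$. Almost surely $\phi(z)$ is antipodal to $\phi(u_1)$, so all its antipodes have type $\theta_1$. By 1 and Lemma~\ref{lem:measures}.3 it is almost surely transverse to $\phi(u_2)$. In an apartment spanned by opposite chambers containing these two points, the antipode of $\phi(z)$ shares a chamber with $\phi(u_2)$. Therefore
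\[
\angle(\theta_1,\theta_2)=\pi-\angle(\phi(z),\phi(u_2))=\pi/m=\angle(\phi(u_1),\phi(u_2)),
\]
which proves 2.
\end{proof}

\subsection{Projectivities}

For $y\in\calV_1$ let $R_y$ be the compact set of points of $\calV_2$ that share a closed chamber with $y$, and symmetrically for $y\in\calV_2$. Consider the triples $(y,a,y')$ with $y\in\calV_i$, $a\in R_y$ and $y'$ antipodal to $y$. They form a locally compact space on which $H$ acts transitively, since $H$ is transitive on chambers and $U_y$ fixes $a$. Such a triple lies in an apartment, so there is a unique geodesic from $y$ through $a$ to $y'$. Let $[y\to y'](a)$ be its point at distance $\pi/m$ from $y'$.

This point lies in $R_{y'}$: this is true for the triples in the image of almost every $\partial F$, hence for all triples. It depends continuously on the triple, by equivariance and transitivity. The maps $[y\to y']$ and $[y'\to y]$ are mutually inverse. Since $U_y$ fixes $R_y$ pointwise, we have
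\begin{equation}\label{eq:even}
[y\to hy']=h\circ[y\to y']\qquad\text{for }h\in U_y .
\end{equation}
So a composition of an even number of these maps is the restriction of an element of $H$.

Call a pair $(u,z)$ of opposite vertices of $\partial X$ \emph{good} if $\phi(u)$ and $\phi(z)$ are antipodal and if, for almost every $a\in R_u$,
\[
\phi(a)\in R_{\phi(u)}\qquad\text{and}\qquad\phi\big([u\to z](a)\big)=[\phi(u)\to\phi(z)]\big(\phi(a)\big).
\]
The condition is symmetric in $u$ and $z$. Almost every pair is good by Proposition~\ref{prop:boundary}, Lemma~\ref{lem:generic}.2, and Lemma~\ref{lem:measures}.1 and~\ref{lem:measures}.3.

\begin{proposition}\label{prop:residue}
For almost every vertex $u$ there is a continuous map $\phi_u\colon R_u\to R_{\phi(u)}$ that agrees with $\phi$ almost everywhere and satisfies $\angle(\phi_u(a),\phi_u(b))=2\pi/m$ for all $a\ne b$.
\end{proposition}

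\begin{proof}
By Fubini's theorem almost every $u$ has the following property: for every $n\geq1$ and almost every chain $u=z_0,z_1,\dots,z_{2n}=u$ of vertices of successively opposite types, all pairs $(z_i,z_{i+1})$ are good. Fix such a $u$ and write $\psi=\phi|_{R_u}$.

Let $\Pi$ be the group of those even projectivities $g$ of $R_u$ for which there is an $h\in H$ with $\psi\circ g=h\circ\psi$ almost everywhere. By \eqref{eq:even} it contains the projectivity of every chain of good pairs. These chains are dense among all chains, and projectivities depend continuously on their chains. So the closure $P$ of $\Pi$ in $\Aut(T_u)$ contains all even projectivities and is $2$-transitive on $R_u$. Hence $P$ is ergodic on $R_u\times R_u$, and so is its dense subgroup $\Pi$.

Embed the flag variety containing $R_{\phi(u)}$ equivariantly into a projective space. Let $\PP(V)$ be the smallest projective subspace containing almost all values of $\psi$. By Lemma~\ref{lem:zeroone} its proper subspaces have measure zero. So for $g\in\Pi$ there is a unique $\ell_g\in\PGL(V)$ with $\psi\circ g=\ell_g\circ\psi$ almost everywhere, and $g\mapsto\ell_g$ is a homomorphism.

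This homomorphism is continuous. Indeed, let $g_n\to1$ in $\Pi$ and represent $\ell_{g_n}$ by matrices of norm one. After passing to a subsequence these converge to a matrix $\ell\ne0$, and $\psi\circ g_n\to\psi$ almost everywhere. Almost every line $\psi(a)$ lies outside the kernel of $\ell$ and is therefore an eigenline of $\ell$. As proper subspaces are null, $\ell$ is a scalar.

So $g\mapsto\ell_g$ extends continuously to $P$, and $\psi\circ g=\ell_g\circ\psi$ holds almost everywhere for each $g\in P$. Since $P$ is transitive on $R_u$, the map $\psi$ agrees almost everywhere with a $P$-equivariant map $\phi_u$ \cite[Proposition~B.5]{Zim84}. This map is continuous, and so it takes all its values in the closed set $R_{\phi(u)}$.

The function $\angle(\phi_u(a),\phi_u(b))$ is lower semicontinuous and $\Pi$-invariant. It takes finitely many values, all at most $2\pi/m$. So the set $O$ of pairs where it equals $2\pi/m$ is open and $\Pi$-invariant. For almost every $u$ the set $O$ is not empty: by Lemma~\ref{lem:measures}.1 and Proposition~\ref{prop:boundary}, the two neighbors of $u$ in a random apartment through $u$ almost surely form a pair in $O$. Every $\Pi$-orbit of pairs of distinct points is dense, so $O$ contains all such pairs.
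\end{proof}

\subsection{The embedding of the polygon}

\begin{proposition}\label{prop:embedding}
There is an isometric embedding $\partial X\to\partial Y$ that maps every edge into a closed chamber.
\end{proposition}

\begin{proof}
Call a vertex $u$ \emph{typical} if Proposition~\ref{prop:residue} holds for it and $(u,z)$ is good for almost every $z$. Call an edge $\{u,a\}$ \emph{typical} if both vertices are, $\phi(a)=\phi_u(a)$ and $\phi(u)=\phi_a(u)$. These conditions are measurable, since $\phi_u(a)$ is the essential limit of $\phi|_{R_u}$ at $a$. By Lemma~\ref{lem:measures}.1 almost every edge is typical.

Suppose that typical vertices $u_n$ converge to a vertex $u$ and that $\phi(u_n)\to y$. We can choose a typical vertex $z$ such that $z$ is opposite $u$, the point $\phi(z)$ is antipodal to $y$, and all pairs $(u_n,z)$ are good. Indeed, by Lemmas~\ref{lem:measures}.2 and~\ref{lem:generic}.1 these are countably many conditions that each hold almost everywhere. The continuous maps $\phi_{u_n}$ and $[\phi(z)\to\phi(u_n)]\circ\phi_z\circ[u_n\to z]$ agree almost everywhere and hence everywhere. Therefore
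\begin{equation}\label{eq:limit}
a_n\in R_{u_n},\ a_n\to a\quad\Longrightarrow\quad\phi_{u_n}(a_n)\to\big([\phi(z)\to y]\circ\phi_z\circ[u\to z]\big)(a).
\end{equation}
In particular, if typical edges $\{u_n,a_n\}$ converge and $\phi(u_n)$ converges, then so does $\phi(a_n)$.

Let $\Delta'$ be the set of vertices $x$ with the following property: for almost every edge $\{v,a\}$, where $v$ has the type opposite to that of $x$, all edges of the geodesic from $v$ through $a$ to $x$ are typical. It is conull, and hence dense, by Lemma~\ref{lem:measures}.3. Let $x_n\in\Delta'$ converge to an arbitrary vertex $x$. Choose one edge $\{v,a\}$ that works for all $x_n$ and has $v$ opposite $x$. The geodesics from $v$ through $a$ to $x_n$ converge. Applying the previous paragraph to their edges one after another, starting at $v$, shows that $\phi(x_n)$ converges. Hence $\phi|_{\Delta'}$ extends to a continuous map $\bar\phi\colon\Delta_1\sqcup\Delta_2\to\calV_1\sqcup\calV_2$.

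For almost every vertex $u'$ we have $\bar\phi=\phi_{u'}$ almost everywhere on $R_{u'}$, hence everywhere on $R_{u'}$. Given an arbitrary vertex $u$, choose vertices $u_n\in\Delta'$ of this kind converging to $u$, and choose $z$ as above. For $a\in R_u$ the vertices $a_n=[z\to u_n]([u\to z](a))$ converge to $a$. Let $h\in U_{\phi(z)}$ take $\phi(u_1)$ to $\bar\phi(u)$. By \eqref{eq:limit} and \eqref{eq:even},
\[
\bar\phi(a)=\big([\phi(z)\to\bar\phi(u)]\circ\phi_z\circ[u\to z]\big)(a)=h\,\phi_{u_1}(a_1).
\]
As $a\mapsto a_1$ is a bijection, $\bar\phi$ maps $R_u$ into $R_{\bar\phi(u)}$, and it maps distinct neighbors of $u$ to points at distance $2\pi/m$.

Extend $\bar\phi$ over the edges by geodesics. Then every geodesic of $\partial X$ is mapped to a local geodesic of the same length, which is at most $\pi$. In a $\CAT(1)$ space such a local geodesic is a geodesic \cite[Proposition~II.1.4]{BH99}.
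\end{proof}

\subsection{Root groups}

The last step is geometric. It is a variant of the known fact that thick subbuildings of full dimension in Moufang buildings are Moufang, cf.\ \cite{VM98,KL06}. Here the polygon may have smaller dimension than $\partial Y$ and need not be a subcomplex.

\begin{proposition}\label{prop:moufang}
Let $\calP$ be a thick generalized $m$-gon, $m\ge3$, that is isometrically embedded in $\partial Y$ in such a way that every edge lies in a closed chamber. Then $\calP$ is Moufang.
\end{proposition}

\begin{proof}
Let $u_0,\dots,u_m$ be a geodesic of $\calP$ and let $a,a'\ne u_1$ be neighbors of $u_0$. Both are antipodal to $u_{m-1}$, so there is a $g\in U_{u_{m-1}}$ with $ga=a'$. We show that $g$ fixes all neighbors of $u_1,\dots,u_{m-1}$ and preserves $\calP$.

The element $g$ fixes $u_{m-2}$ and $u_m$, because each shares a chamber with $u_{m-1}$. It takes the unique geodesic from $u_{m-2}$ to $a$ to the one from $u_{m-2}$ to $a'$, so it also fixes $u_0$. Choose an apartment of $\partial Y$ containing the edge $\{u_0,u_1\}$ and the point $u_m$. It contains the half-circle $u_0,\dots,u_m$. The intersection of $U_{u_{m-1}}$ with the Levi subgroup fixing $u_0$ and $u_m$ is generated by the root groups of the roots $\beta$ with $\beta(u_0)=0<\beta(u_{m-1})$. These roots are positive on the whole open half-circle. Hence $g\in U_{u_j}$ for $0<j<m$, and $g$ fixes all neighbors of these vertices.

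Let $\calP'$ be the set of vertices of $\calP$ that are also vertices of $g\calP$. Geodesics of length less than $\pi$ in $\partial Y$ are unique. So with two non-opposite vertices, $\calP'$ contains all vertices on the geodesic between them. Call a vertex of $\calP'$ \emph{full} if all its neighbors in $\calP$, and at least one opposite vertex, lie in $\calP'$. The set $\calP'$ contains $a',u_0,\dots,u_m$ and thus the apartment of $\calP$ that they span. So $u_1$ and $u_2$ are full; this is where we use $m\ge3$.

If $u$ is full and $z\in\calP'$ is opposite $u$, then $z$ is full, because every neighbor of $z$ lies on the geodesic from some neighbor of $u$ to $z$. Now let $u,u'$ be adjacent full vertices and let $b\ne u$ be a neighbor of $u'$. Choose a third neighbor $b'$ of $u'$ and a vertex $z\in\calP'$ opposite $u'$. The neighbor $z'$ of $z$ on the geodesic from $b'$ to $z$ lies in $\calP'$ and is opposite both $u$ and $b$. So $z'$ is full, and then $b$ is full. Since $\calP$ is connected, all its vertices are full.

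Thus $\calP\subseteq g\calP$. Exchanging $a$ and $a'$ gives $\calP\subseteq g^{-1}\calP$, so $g$ is an automorphism of $\calP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By Propositions~\ref{prop:embedding} and~\ref{prop:moufang} the polygon $\partial X$ is Moufang. So $X$ is Bruhat--Tits by Theorem~\ref{thm:classification}.
\end{proof}

\section{Arithmeticity, quasi-isometries and finite quotients}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:galois} shows that 1 implies 2. If $\Gamma$ is arithmetic, inducing the adjoint representation from $\Gamma\cap\bfG(k)$ gives a faithful representation, so 2 implies 3. Since $\Gamma$ is infinite, 3 implies 4. Finally, 4 implies 1 by Theorem~\ref{thm:linear} in dimension two and by Theorem~\ref{thm:classification} in higher dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
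One direction is the \v Svarc--Milnor lemma. For the other, let $\Gamma$ be quasi-isometric to $X$. Left multiplication gives a proper and cobounded quasi-action of $\Gamma$ on $X$ with uniform constants. By \cite[Theorem~1.1.3]{KL97} every quasi-isometry of $X$ is at bounded distance from a unique automorphism, with a bound depending only on the constants. As in \cite[Section~4]{TW25}, this turns the quasi-action into a proper and cocompact action. Its kernel is finite and its image is a uniform lattice, which is arithmetic by Theorem~\ref{thm:galois}.

In positive characteristic a uniform arithmetic lattice comes from an anisotropic absolutely almost simple group over a global function field, and such groups have type $A$ by a theorem of Harder \cite{Har75}, see also \cite[Section~IX.1.6]{Mar91}. The fundamental group of a finite complex covered by $X$ is quasi-isometric to $X$, which gives the last assertion.
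\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quotients}]
Let $N$ be the intersection of the kernels of all homomorphisms $\Gamma\to\GL_n(R)$. For each $\gamma\notin N$ choose such a homomorphism, over a ring $R_\gamma$, that is non-trivial on $\gamma$. Together they embed $\Gamma/N$ into $\GL_n(\prod_\gamma R_\gamma)$. So $\Gamma/N$ is finite by Theorem~\ref{thm:linear}.

On the other hand, a uniform arithmetic lattice is an infinite, finitely generated linear group. By Malcev's theorem there is an $n$ such that it has arbitrarily large quotients that embed into $\GL_n$ over finite fields. So a uniform lattice is arithmetic if and only if such an $n$ exists, and this is a property of its profinite completion.
\end{proof}

\end{document}
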